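\documentclass{llncs}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Families of Sets with a Forbidden Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A family of $k$-element subsets of an $n$-element set is called {\em $\ell$-avoiding} if no two of its members have exactly $\ell$ elements in common. Erd\H os and S\'os asked how large such a family can be. We prove that, for an absolute constant $C$, if $n\ge Ck$ and $k\ge Ct\log\min(k,n/k)$, then the largest $(t-1)$-avoiding families are precisely the largest $t$-intersecting families, which were determined by Ahlswede and Khachatrian. This covers every $n\ge Ck$ when $t\le k/(C\log k)$, and it allows $t$ to be linear in $n$ when $k$ is. We also prove a version for pairs of families, under a condition on $k$ that is best possible up to a constant factor. Our results extend work of Frankl, F\"uredi, Ellis, Keller, Lifshitz, Kupavskii, and Zakharov.
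\end{abstract}

\section{Introduction}

Erd\H os, Ko, and Rado~\cite{EKR61} determined, for large $n$, the largest families of $k$-element subsets of an $n$-element set in which any two members share at least $t$ elements. They are the {\em stars}, each consisting of all $k$-sets that contain a fixed $t$-set, its {\em center}. For smaller $n$ other families can do better, and the complete answer was found by Ahlswede and Khachatrian~\cite{AK97}. Erd\H os and S\'os (see~\cite{Er75}) asked what remains of this theory if, instead of all intersection sizes below $t$, we forbid only the single size $t-1$.

\smallskip

We write $[n]=\{1,\dots,n\}$, and all logarithms are natural. Unless stated otherwise, a {\em family} consists of $k$-element subsets of $[n]$. A pair of families $(A,B)$ is {\em $t$-intersecting} if $|a\cap b|\ge t$ for all $a\in A$, $b\in B$, and it is {\em $\ell$-avoiding} if $|a\cap b|\ne\ell$ for all $a\in A$, $b\in B$. A single family $A$ has one of these properties if the pair $(A,A)$ does. Let
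$$F(h,i)=\{x\subseteq[n]\;:\;|x|=k,\ |x\cap[h]|\ge i\}.$$
The families $F(t+2r,t+r)$, $r\ge0$, and their images under permutations of $[n]$ are the {\em Frankl families}. They are $t$-intersecting, and we denote the size of the largest one by $M=M(n,k,t)$. The theorem of Ahlswede and Khachatrian says that for $t\ge2$ and $n>2k-t$, every $t$-intersecting family has at most $M$ members, and only Frankl families attain this bound. Every $t$-intersecting family is $(t-1)$-avoiding, so the question is when the weaker condition leads to the same answer.

\smallskip

Erd\H os conjectured that it does if $k\ge2t$ and $n$ is large in terms of $k$. This was proved by Frankl~\cite{Fr77} for $t=2$ and by Frankl and F\"uredi~\cite{FF85} in general; their method needs $n$ to be far larger than any polynomial of $k$. The theorems of Frankl and Wilson~\cite{FW81} and of Frankl and R\"odl~\cite{FR87} give strong upper bounds for smaller $n$, but not the exact maximum. For {\em fixed} $t$, Keller and Lifshitz~\cite{KL21} obtained the exact answer when $k$ and $n/k$ are large in terms of $t$. Ellis, Keller, and Lifshitz~\cite{EKL24} extended this to $2t\le k\le(1/2-\varepsilon)n$ and $n\ge n_0(t,\varepsilon)$. For {\em growing} $t$, Kupavskii and Zakharov~\cite{KZ24} settled the case $n=\lceil k^\alpha\rceil$, $t=\lceil k^\beta\rceil$, where $\beta<1/2$, $\alpha>1+2\beta$, and $k$ is large. See~\cite{KS26} for a recent account. To our knowledge, no exact result was available for $t\ge\sqrt k$ with $n$ polynomial in $k$.

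The purpose of this paper is to solve the problem for $n\ge Ck$ and all $t$ up to a logarithmic factor of $k$. When $n/k$ is bounded, only a constant factor is lost.

\medskip
\noindent
{\bf Theorem 1.} {\em There is an absolute constant $C$ with the following property. Let $2\le t\le k$, and suppose that
$$n\ge Ck\qquad\mbox{and}\qquad k\ge Ct\log\min(k,n/k).$$
Then every $(t-1)$-avoiding family has at most $M(n,k,t)$ members, and only Frankl families attain this bound.}
\medskip

In the notation above, Theorem~1 applies to all $\beta<1$ and $\alpha>1$. It also applies to $k=\lfloor\kappa n\rfloor$ and $t=\lfloor\tau n\rfloor$, for every small $\kappa>0$ and every $\tau>0$ that is small in terms of $\kappa$. This lies in the range of the Frankl-R\"odl theorem, and the extremal families there are not stars. The values of the parameters that are not covered are discussed in Section~\ref{rest}.

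For the most part, we work with pairs of families.

\medskip
\noindent
{\bf Theorem 2.} {\em There is an absolute constant $C$ with the following property. Let $t\ge2$, $n\ge Ck$, and $k\ge Ct\log(n/k)$. Then every $(t-1)$-avoiding pair $(A,B)$ satisfies $|A|\cdot|B|\le M(n,k,t)^2$. In case of equality, the pair is $t$-intersecting.}
\medskip

The condition on $k$ in Theorem~2 cannot be weakened by more than a constant factor; see Section~\ref{rest}.

\smallskip

Our starting point is an idea of Pach and Tardos~\cite{PT15}, who studied cross-intersecting families of vectors. Building on an argument of Moon~\cite{Mo82}, they showed that in a pair maximizing the product of the sizes, every coordinate is either irrelevant or strongly biased. Then they used entropy to bound the number of biased coordinates. We carry this dichotomy over to $k$-sets, and to pairs that are only nearly optimal.

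Let $Z$ denote the maximum of $|A|\cdot|B|$ over all $t$-intersecting pairs. A $t$-intersecting pair is {\em saturated} if no further $k$-set can be added to either family. An element of $[n]$ is {\em heavy} for $(A,B)$ if it belongs to more than $3/4$ of the members of $A$ and to more than $3/4$ of the members of $B$.

\medskip
\noindent
{\bf Theorem 3.} {\em Let $2\le t\le k/2$, $n\ge2^{10}k$, and $0\le\Delta\le1/2$. Let $(A,B)$ be a $t$-intersecting pair with $|A|\cdot|B|\ge e^{-\Delta}Z$. Then there is a saturated $t$-intersecting pair $(J,K)$ such that
\begin{enumerate}
\item $|J|\cdot|K|\ge|A|\cdot|B|$, and both $|A\setminus J|$ and $|B\setminus K|$ are at most $\Delta\binom nk$;
\item the set $T$ of heavy elements of $(J,K)$ satisfies $|T|<2t$, and $|x\cap y\cap T|\ge t$ for all $x\in J$, $y\in K$.
\end{enumerate}}
\medskip

Since $(J,K)$ is saturated, part 2 implies that whether a $k$-set $x$ belongs to $J$ or to $K$ depends only on its {\em trace} $x\cap T$.

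We also need the value of $Z$. For $n\ge(t+1)(k-t+1)$, the next statement is known from the work of Zhang and Wu~\cite{ZW25} and of Tanaka and Tokushige~\cite{TT25}. We include a proof that covers the whole range we need.

\medskip
\noindent
{\bf Lemma 4.} {\em If $2\le t\le k/2$ and $n\ge2^{10}k$, then $Z=M^2$.}
\medskip

The link between avoiding and intersecting pairs is the following removal theorem. Its error term is exponentially small in $k$, uniformly in $\ell$. Removal lemmas for disjoint pairs, with a different kind of dependence on the parameters, were proved by Friedgut and Regev~\cite{FrR18}.

\medskip
\noindent
{\bf Theorem 5.} {\em There is an absolute constant $0<c\le1/10$ with the following property. If $k\le cn$ and $0\le\ell\le ck$, then every $\ell$-avoiding pair can be made $(\ell+1)$-intersecting by deleting at most $e^{-ck}\binom nk$ members from each family.}
\medskip

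Together, Theorems~3 and~5 show that an extremal avoiding pair is very close to a $t$-intersecting pair determined by fewer than $2t$ elements. To prove Theorem~2, we then show that the exceptional members exclude more sets than they contribute. This plan of approximation followed by an exact comparison is the one used in~\cite{KL21,EKL24}.

When $n$ is very large, the error in Theorem~5 exceeds the size of a star. In this range we apply Theorem~5 inside the individual members of the family, and obtain the remaining case of Theorem~1.

\medskip
\noindent
{\bf Theorem 6.} {\em There is an absolute constant $C$ with the following property. If $2\le t\le k$, $k\ge Ct\log k$, and $n\ge k^5$, then every $(t-1)$-avoiding family with at least $\binom{n-t}{k-t}$ members is a star.}

\section{Using entropy: Proof of Theorem~3}

Throughout the paper, we put $p=k/n$ and $N=\binom nk$, and we write $x-i+j$ for $(x\setminus\{i\})\cup\{j\}$. The {\em density} of a family of $s$-subsets of a set $W$ is its size divided by $\binom{|W|}s$. In this section and the next, we assume that $2\le t\le k/2$ and $p\le2^{-10}$.

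Let $u\subseteq D\subseteq[n]$ with $|D|\le k/2$. Exposing the elements of $D$ one by one, we see that
\begin{equation}\label{trace}
\mbox{at least }(p/2)^{|D|}N\mbox{ of the $k$-sets $x$ satisfy }x\cap D=u.
\end{equation}
In particular, a star has at least $(p/2)^tN$ members, so that
\begin{equation}\label{rho}
Z\ge\rho N^2,\qquad\mbox{where }\rho=(p/2)^{2t}.
\end{equation}

We call an element $i$ {\em relevant} for a $t$-intersecting pair $(A,B)$ if there are $a\in A$ and $b\in B$ with $|a\cap b|=t$ and $i\in a\cap b$. The first lemma is the counterpart of \cite[Lemma~9]{PT15}.

\medskip
\noindent
{\bf Lemma 7.} {\em Suppose that some element is relevant but not heavy for the $t$-intersecting pair $(A,B)$. Then, for some $v>0$, we can enlarge one family and delete a fraction $v$ of the other so that the pair remains $t$-intersecting and the product of the sizes is multiplied by at least $e^v$.}
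\medskip

\noindent
{\em Proof.} Let $i$ be such an element. Let $P_A$ and $P_B$ be the families of those $a\in A$ and $b\in B$, respectively, that occur in a pair with $|a\cap b|=t$ and $i\in a\cap b$. Put $u=|P_A|/|A|$ and $v=|P_B|/|B|$. By symmetry, we may assume that $u\ge v>0$. All members of $P_A$ and $P_B$ contain $i$, which is not heavy, so $v\le3/4$. Define
$$A'=A\cup\{a-i+j\;:\;a\in P_A,\ j\notin a\},\qquad B'=B\setminus P_B.$$
If $a\in P_A$ and $b\in B'$, then $|(a\setminus\{i\})\cap b|\ge t$, since otherwise $b$ would belong to $P_B$. Thus, $(A',B')$ is $t$-intersecting.

For each $a\in P_A$, fix $b\in B$ with $|a\cap b|=t$ and $i\in b$. For each of the at least $n-2k$ elements $j\notin a\cup b$, the set $a-i+j$ meets $b$ in $t-1$ elements, so it belongs to $A'\setminus A$. Any set arises from at most $k$ pairs $(a,j)$, because the set and its element $j$ determine $a$. Hence, $|A'\setminus A|\ge(n/k-2)|P_A|\ge12|P_A|$. The product is therefore multiplied by at least
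$$(1+12v)(1-v)\ge1+2v\ge e^v,$$
where we used that $v\le3/4$. \qed

\medskip
\noindent
{\bf Lemma 8.} {\em A pair $(A,B)$ with $|A|\cdot|B|\ge Z/2$ has fewer than $2t$ heavy elements.}
\medskip

\noindent
{\em Proof.} Let $T$ be the set of heavy elements, let $h=|T|$, and let $x$ be a uniformly random member of $A$. Its entropy is $\log|A|$. By the concavity of the logarithm, every real function $f$ on the $k$-sets satisfies
$$\log|A|+{\rm E}f(x)\le\log\sum_{|z|=k}e^{f(z)}.$$
Take $f(z)=|z\cap T|\log(1/p)$. Then ${\rm E}f(x)\ge(3h/4)\log(1/p)$. A set $S$ is contained in at most $p^{|S|}N$ of the $k$-sets, so
$$\sum_{|z|=k}e^{f(z)}=\sum_{|z|=k}\ \sum_{S\subseteq z\cap T}(1/p-1)^{|S|}\le N\sum_{S\subseteq T}(1-p)^{|S|}\le2^hN.$$
As $2\le p^{-0.1}$, we obtain $|A|\le(2p^{3/4})^hN\le p^{0.65h}N$. The same bound holds for $B$. On the other hand, (\ref{rho}) gives $|A|\cdot|B|\ge p^{2.3t}N^2$. Thus, $1.3h\le2.3t$. \qed

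\medskip
\noindent
{\em Proof of Theorem~3.} Starting with $(A,B)$, repeat the following step. If the current pair is not saturated, add a set to one of the families. Otherwise, apply Lemma~7, if possible. Each step increases the product, so we end with a saturated pair $(J,K)$ for which every relevant element is heavy. The product never exceeds $Z$, so the numbers $v$ occurring in the process add up to at most $\Delta$. Hence, at most $\Delta N$ sets are deleted altogether, which proves part 1.

By Lemma~8, we have $|T|<2t$. Suppose that some $x\in J$ and $y\in K$ satisfy $|x\cap y\cap T|<t$, and choose them with $|x\cap y|$ as small as possible. There is an element $i\in(x\cap y)\setminus T$, and it is not relevant. Therefore, $x\setminus\{i\}$ meets every member of $K$ in at least $t$ elements. By saturation, $x'=x-i+j$ belongs to $J$ for any $j\notin x\cup y$. But $x'\cap y=(x\cap y)\setminus\{i\}$, contradicting our choice. \qed

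\section{Shifted families: Proof of Lemma~4}

A family $A$ is {\em shifted} if $x-j+i\in A$ whenever $x\in A$, $j\in x$, $i\notin x$, and $i<j$. Shifting two families simultaneously preserves their sizes and the $t$-intersecting property; see~\cite{Fr87}. We will use the pushing-pulling operation of Ahlswede and Khachatrian~\cite{AK99}. Applied to a product of sizes, it produces an error of second order, which we control by the bias of the heavy elements.

\medskip
\noindent
{\em Proof of Lemma~4.} Clearly, $Z\ge M^2$. Let $(A,B)$ be a $t$-intersecting pair of shifted families with $|A|\cdot|B|=Z$. Theorem~3 with $\Delta=0$ must return the pair $(A,B)$ itself. In a shifted family, smaller elements belong to at least as many members as larger ones. Thus, the set of heavy elements is $[h]$ for some $h<2t$.

We claim that $A$ and $B$ are invariant under all permutations of $[h]$. Suppose not. Let $g<h$ be the largest number such that both are invariant under the permutations of $[g]$, and put $s=g+1$. For $1\le i\le g$, define
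\begin{align*}
A_i&=\{x\in A\;:\;|x\cap[g]|=i,\ s\notin x,\ x-j+s\notin A\mbox{ for }j\in x\cap[g]\},\\
A_i^*&=\{x-j+s\;:\;x\in A_i,\ j\in x\cap[g]\},
\end{align*}
and define $B_i$ and $B_i^*$ analogously. By invariance, it does not matter whether the last condition on $x$ is required for one $j$ or for all. The family $A_i$ is invariant under the permutations of $[g]$, and $|A_i^*|=|A_i|\cdot i/(g-i+1)$. Since the families are shifted and $g$ is maximal, we may assume that $A_i\ne\emptyset$ for some $i$. Put $i'=g+t-i$.

Let $z\in A_i^*$ and $y\in B$ satisfy $|z\cap y|<t$. We show that $y\in B_{i'}$. For every $j\in[g]\setminus z$, the set $x=z-s+j$ belongs to $A$. This forces $s\notin y$, $j\in y$, and $|x\cap y|=t$. In particular, $[g]\subseteq x\cup y$. For each $f\in x\cap y$, the set $y-f+s$ meets $x$ in $t-1$ elements, so it does not belong to $B$. As $B$ is shifted, this gives $x\cap y\subseteq[g]$. Hence, $|y\cap[g]|=g+t-i$ and $y\in B_{i'}$.

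By saturation, such a set $y$ exists for every $z\in A_i^*$. Therefore, $B_{i'}\ne\emptyset$ and $t\le i,i'\le g$. The previous paragraph, and its symmetric version, show that both $(A\cup A_i^*,B\setminus B_{i'})$ and $(A\setminus A_i,B\cup B_{i'}^*)$ are $t$-intersecting. Put $u=|A_i|/|A|$ and $v=|B_{i'}|/|B|$. Neither new pair has product greater than $Z$, so
$$\frac{i}{i'-t+1}\,u(1-v)\le v\qquad\mbox{and}\qquad\frac{i'}{i-t+1}\,v(1-u)\le u.$$
Multiplying, we get
$$\frac i{i-t+1}\cdot\frac{i'}{i'-t+1}\cdot(1-u)(1-v)\le1.$$
Since $i,i'<2t$, both fractions are at least $2t/(t+1)\ge4/3$. The element $s$ is heavy, and it is missing from all members of $A_i$ and $B_{i'}$. Thus, $u,v<1/4$, a contradiction. This proves the claim.

\smallskip

The traces of $A$ and $B$ on $[h]$ are $t$-intersecting. By the claim, it follows that $A\subseteq F(h,i)$ and $B\subseteq F(h,j)$ for some $t\le i,j\le h$ with $i+j=h+t$. Let $L_l=\binom hl\binom{n-h}{k-l}$. This sequence is log-concave, and hence so are its tail sums $|F(h,l)|$. Therefore, it is enough to bound $|F(h,i)|\cdot|F(h,j)|$ when $j=i$ or $j=i-1$. In the first case, $F(h,i)$ is a Frankl family and we are done.

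In the second case, put $f=|F(h,i)|$ and $L=L_{i-1}$, so that the product is $f(f+L)$. Now $F(h-1,i-1)$ and $F(h+1,i)$ are Frankl families. Their sizes are $f+\varphi_1L$ and $f+\varphi_2L$, where
$$\varphi_1=\frac{h-i+1}h,\qquad\varphi_2=\frac{k-i+1}{n-h}.$$
Let $\varphi=\max(\varphi_1,\varphi_2)$. For $i-1\le l<h$, we have
$$\frac{L_{l+1}}{L_l}=\frac{h-l}{l+1}\cdot\frac{k-l}{n-h-k+l+1}\le\frac{\varphi_1}{1-\varphi_1}\cdot\frac{\varphi_2}{1-\varphi_2}\le\frac{\varphi^2}{(1-\varphi)^2}.$$
If $\varphi<1/2$, summing a geometric series gives $(1-2\varphi)f\le\varphi^2L$. If $\varphi\ge1/2$, this inequality is trivial. It is equivalent to $f(f+L)\le(f+\varphi L)^2$, and the right-hand side is at most $M^2$. \qed

\section{Deleting few sets: Proofs of Theorems~5 and~2}

We quote the main lemma from Razborov's paper on the disjointness function.

\medskip
\noindent
{\bf Lemma 9.} \cite{Ra92} {\em There are absolute constants $0<\alpha,\delta<1$ with the following property. Let $X$ and $Y$ be families of $m$-subsets of a set of size $4m-1$. For $j=0,1$, let $\nu_j$ be the probability that $x\in X$ and $y\in Y$, where $(x,y)$ is a uniformly random pair of $m$-sets with $|x\cap y|=j$. Then $\nu_1\ge\alpha\nu_0-e^{-\delta m}$.}
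\medskip

The lemma is usually stated for large $m$; decreasing $\alpha$ makes it trivial for the remaining values. By averaging over all $(4m-1)$-element subsets, it also holds on every larger ground set.

Lemma~9 tells us that an avoiding pair has {\em few} small intersections. The next lemma allows us to destroy {\em all} of them.

\medskip
\noindent
{\bf Lemma 10.} {\em Let $a_1,\dots,a_s$ be distinct $k$-subsets of $[n]$, let $b_1,\dots,b_s$ be distinct $k$-subsets of $[n]$, and suppose that $a_i\cap b_i=\emptyset$ for all $i$. If $s=\theta N$, then there are at least $\theta^3e^{-15k^2/n}N^2$ pairs $(i,j)$ with $a_i\cap b_j=\emptyset$.}
\medskip

\noindent
{\em Proof.} Let $D$ be the set of pairs $(i,j)$ with $a_i\cap b_j=a_j\cap b_i=\emptyset$. Choose $U\subseteq[n]$ uniformly at random, and let $X$ be the number of indices $i$ with $a_i\subseteq U$ and $b_i\cap U=\emptyset$. We have ${\rm E}X=4^{-k}s$ and
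$${\rm E}X^2=16^{-k}\sum_{(i,j)\in D}2^{|a_i\cap a_j|+|b_i\cap b_j|}.$$
From $({\rm E}X)^2\le{\rm E}X^2$ and H\"older's inequality, we obtain
$$s^2\le|D|^{1/2}\Big(\sum_{i,j}16^{|a_i\cap a_j|}\Big)^{1/4}\Big(\sum_{i,j}16^{|b_i\cap b_j|}\Big)^{1/4}.$$
As in the proof of Lemma~8, every $k$-set $a$ satisfies
$$\sum_{|z|=k}16^{|a\cap z|}\le N\sum_{S\subseteq a}(15p)^{|S|}\le Ne^{15pk}.$$
Thus, $s^4\le|D|\cdot sNe^{15pk}$, as required. \qed

\medskip
\noindent
{\em Proof of Theorem~5.} Let $(A,B)$ be $\ell$-avoiding. Fix $I\subseteq[n]$ with $|I|=j<\ell$. For $j\le i\le\ell$, let $q_i$ be the probability that $a\in A$ and $b\in B$, where $(a,b)$ is a uniformly random pair of $k$-sets with $I\subseteq a\cap b$ and $|a\cap b|=i$.

For $i<\ell$, take an $i$-set $I'\supseteq I$, and apply Lemma~9 to the members of $A$ and $B$ that contain $I'$, with $I'$ removed. Averaging over $I'$, we get
$$q_{i+1}\ge\alpha q_i-e^{-\delta(k-\ell)}.$$
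(Klauck~\cite{Kl10} extended Lemma~9 to larger intersections in a similar way.) Since $q_\ell=0$, it follows that
$$q_j\le\ell\alpha^{-\ell}e^{-\delta(k-\ell)}\le e^{-\delta k/2},$$
provided that $c$ is small enough.

Consider a maximal matching in the bipartite graph formed by the pairs $(a,b)\in A\times B$ with $a\cap b=I$. Write its size as $\theta\binom{n-j}{k-j}$. Lemma~10, applied on the ground set $[n]\setminus I$, gives $\theta^3e^{-15ck}\le q_j$. Hence, $\theta\le e^{-\delta k/12}$ if $15c\le\delta/4$.

Delete the sets covered by these matchings, for all $I$ with $|I|<\ell$. The remaining pair has no intersection of size at most $\ell$. Each family loses at most
$$e^{-\delta k/12}\sum_{j<\ell}\binom nj\binom{n-j}{k-j}=e^{-\delta k/12}N\sum_{j<\ell}\binom kj\le e^{-\delta k/12}(e/c)^{ck}N$$
members. This is at most $e^{-ck}N$ if $c$ is small enough. \qed

\medskip

We will use twice the following consequence of the Kruskal-Katona theorem, due to Bollob\'as and Thomason.

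\medskip
\noindent
{\bf Lemma 11.} \cite{BT87} {\em Let $X$ be a family of $s$-subsets of a set $W$ with density $\eta>0$, and let $0\le j\le s$. Then the $j$-sets contained in some member of $X$ form a family of density at least $\eta^{j/s}$.}
\medskip

\noindent
{\em Proof of Theorem~2.} Let $(A,B)$ be a $(t-1)$-avoiding pair with $|A|\cdot|B|\ge Z$. By Lemma~4, it suffices to show that it is $t$-intersecting. We take $C$ so large that Theorems~3 and~5 apply, $k\ge6t$, and $e^{-ck}\le\rho^8$. The last inequality follows from $k\ge Ct\log(1/p)$. Note that $\rho\le2^{-44}$.

By (\ref{rho}), both families have at least $\rho N$ members. Thus, Theorem~5 deletes at most a fraction $\rho^7$ of each, and leaves a $t$-intersecting pair with product at least $e^{-4\rho^7}Z$. Theorem~3 now provides a saturated pair $(J,K)$ and a set $T$ with $|T|<2t$ such that
\begin{equation}\label{close}
|A\setminus J|,\ |B\setminus K|\le5\rho^7N\qquad\mbox{and}\qquad|J|,\ |K|\ge\rho N/2.
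\end{equation}
We claim that
\begin{equation}\label{expand}
|K\setminus B|\ge\rho^2\sqrt{|A\setminus J|\cdot N}.
\end{equation}

We may assume that $A\setminus J\ne\emptyset$. Some $u\subseteq T$ is the trace of at least $4^{-t}|A\setminus J|$ members of $A\setminus J$. By saturation, some member of $K$ has a trace $v$ with $|u\cap v|\le t-1$. Recall that then all $k$-sets with trace $v$ belong to $K$.

By averaging, there is a set $I\subseteq[n]\setminus T$ of size $t-1-|u\cap v|$ that is contained in at least a fraction $(p/2)^t$ of the members of $A\setminus J$ with trace $u$. Put $W=[n]\setminus(T\cup I)$, and let $X$ be the family of the intersections of these members with $W$. Its members have size $k_1=k-|u|-|I|$. Since $|X|\ge\rho|A\setminus J|$ and $\binom{|W|}{k_1}\le N$, its density is at least $\rho|A\setminus J|/N$.

Let $k_2=k-|v|-|I|$. If a $k_2$-set $y\subseteq W$ is disjoint from some member of $X$, then $v\cup I\cup y$ meets a member of $A$ in exactly $t-1$ elements, so it belongs to $K\setminus B$. We have $k_2\le(|W|-k_1)/2$. Lemma~11, applied to the complements in $W$ of the members of $X$, shows that these sets $y$ have density at least $(\rho|A\setminus J|/N)^{1/2}$. By (\ref{trace}), we have $\binom{|W|}{k_2}\ge(p/2)^{3t}N=\rho^{3/2}N$. This proves (\ref{expand}).

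\smallskip

By (\ref{close}) and (\ref{expand}), we have $|K\setminus B|\ge(4/\rho)|A\setminus J|$, and therefore
$$\frac{|K\setminus B|}{|K|}\ge2\,\frac{|A\setminus J|}{|J|}.\qquad\mbox{By symmetry,}\quad\frac{|J\setminus A|}{|J|}\ge2\,\frac{|B\setminus K|}{|K|}.$$
Using that $|A|\cdot|B|\ge Z\ge|J|\cdot|K|$ and $\log(1+z)\le z$, we conclude that
\begin{align*}
0\le\log\frac{|A|\cdot|B|}{|J|\cdot|K|}&\le\frac{|A\setminus J|-|J\setminus A|}{|J|}+\frac{|B\setminus K|-|K\setminus B|}{|K|}\\
&\le-\frac{|A\setminus J|}{|J|}-\frac{|B\setminus K|}{|K|}.
\end{align*}
Thus, $A\subseteq J$ and $B\subseteq K$, and the pair $(A,B)$ is $t$-intersecting. \qed

\section{Large ground sets: Proofs of Theorems~6 and~1}

Until the end of the proof of Theorem~6, we assume that $n\ge k^5$ and $k\ge Ct\log k$. We write $R=\binom{n-t}{k-t}$ for the size of a star. The constants implied by the $O$-notation are absolute and do not depend on $C$. Taking $C$ large ensures that $k\ge2^{10}$, that $t/k$ is as small as we wish, and that each factor $k^{O(t)}$ below is at most $e^{\varepsilon k}$, for any absolute constant $\varepsilon>0$ that we need. Since $n\ge k^5$, we have $p\le k^{-4}$, and the numbers $R$, $\binom{n-2k}{k-t}$, $\binom n{k-t}$, and $n^{k-t}/(k-t)!$ differ from one another by a factor of at most $2$.

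The main step is to show that every avoiding family is fairly dense in some star. The kernels used in the proof come from the delta-system method~\cite{DEF78,FF85}.

\medskip
\noindent
{\bf Lemma 12.} {\em If $G$ is a $(t-1)$-avoiding family of size $\xi R$, then some $t$-set is contained in at least $k^{-O(t)}\xi^2R$ members of $G$.}
\medskip

\noindent
{\em Proof.} On average, a $t$-set is contained in $|G|R/N\ge(p/2)^t\xi R$ members. This settles the case $\xi\le p^t$, so we may assume that $|G|\ge p^tR\ge p^{3t}N$. Put $h=6t$ and $m=\lfloor ck/2\rfloor$, where $c$ is the constant in Theorem~5.

Call $z\subseteq[n]$ a {\em kernel} if for every set $X$ with $|X|\le k$ there is $a\in G$ such that $z\subseteq a$ and $(a\setminus z)\cap X=\emptyset$. No two kernels $z,z'$ meet in exactly $t-1$ elements. Indeed, choose $a\supseteq z$ in $G$ with $a\setminus z$ disjoint from $z'$, and then $a'\supseteq z'$ in $G$ with $a'\setminus z'$ disjoint from $a$. Then $a\cap a'=z\cap z'$.

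For each $z$ that is not a kernel, fix a set $X_z$ of at most $k$ elements that meets $a\setminus z$ for every $a\in G$ containing $z$. A {\em flag} is a pair $(y,a)$, where $a\in G$ and $y$ is an $m$-subset of $a$. Given a flag, start with $z=y$, and as long as $z$ is not a kernel, add to it the smallest element of $X_z\cap(a\setminus z)$. The process ends with a kernel $z(y,a)\subseteq a$. For a given $y$, at most $k^j$ different sets can be reached in $j$ steps.

We declare three types of flags {\em bad}. Each type will account for at most a fraction $k^{-t}$ of all $|G|\binom km$ flags.

\smallskip
\noindent
{\bf Type 1.} The process takes at least $h$ steps. The number of such flags is at most
$$\binom nmk^h\binom{n-m-h}{k-m-h}\le(kp)^hN\binom km\le p^{1.5t}|G|\binom km.$$

\noindent
{\bf Type 2.} The flag is not of type 1, and $z(y,a)$ is contained in fewer than $k^{-h-t}|G|\binom km/\binom nm$ members of $G$. For each $y$, there are at most $k^h$ possibilities for this kernel, which gives the required bound.

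\smallskip
\noindent
{\bf Type 3.} Fix $a\in G$, and consider the kernels in $a$ whose size is between $m$ and $m+h$. Take two disjoint sets $D_1,D_2$ of $h$ new elements each. For $i=1,2$, pad each of these kernels to size $m+h$ with elements of $D_i$. We obtain a $(t-1)$-avoiding pair of families on $k+2h$ elements. By Theorem~5, we can discard at most
$$2e^{-cm}\binom{k+2h}{m+h}\le e^{-cm}k^{O(t)}\binom km$$
of these kernels so that any two of the others share at least $t$ elements. The flag $(y,a)$ is of type 3 if $z(y,a)$ is discarded. Each discarded kernel contains at most $k^h$ sets $y$. Since $m=\lfloor ck/2\rfloor$, the required bound follows if $C$ is large.

\smallskip

We say that an $m$-set $y$ {\em predicts} a $t$-set $S$ if $S\subseteq z(y,a)$ for some flag $(y,a)$ that is not bad. Each $y$ predicts at most $k^{h+t}$ sets. Let $Y$ be the largest number of $m$-sets that predict the same $t$-set. We estimate $Y$ from below by double counting.

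Choose $a\in G$ and pairwise disjoint $m$-subsets $y_0,y_1,y_2$ of $a$ uniformly at random, and put $z_i=z(y_i,a)$. Given a flag $(y_0,a)$ that is not of type 1, the set $y_1\cup y_2$ is disjoint from $z_0$ with probability at least $(1-2m/(k-m-h))^h\ge2^{-h}$. Hence, with probability at least
$$(1-k^{-t})2^{-h}-9k^{-t}\ge2^{-h-1},$$
this happens and none of the three flags is bad. In that case, there are $t$-sets $S_i\subseteq z_0\cap z_i$ for $i=1,2$. Consequently, at least
\begin{equation}\label{triples}
2^{-h-1}\,\xi R\,\frac{k!}{m!^2\,(k-2m)!}
\end{equation}
triples $(a,y_1,y_2)$ have the following property: $y_1$ and $y_2$ are disjoint $m$-subsets of $a$, and they predict sets $S_1$ and $S_2$, respectively, that lie in $a\setminus(y_1\cup y_2)$.

Every such triple can be specified as follows. Choose $y_1$, in at most $n^m/m!$ ways. Choose $S_1$ and $S_1\cap S_2$, in $k^{O(t)}$ ways. Choose the $j\le t$ elements of $S_2\setminus S_1$, in at most $n^j$ ways. Choose $y_2$, in at most $Y$ ways. Finally, choose the other $k-2m-t-j$ elements of $a$, in at most $k^{2t}n^{k-2m-t-j}/(k-2m)!$ ways. So the number of triples is at most
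$$k^{O(t)}\,Y\,\frac{n^{k-m-t}}{m!\,(k-2m)!}.$$
Comparing this with (\ref{triples}) and using $R\ge n^{k-t}/(2\,k!)$, we get $Y\ge k^{-O(t)}\xi\binom nm$.

Let $S$ be predicted by $Y$ sets $y$. For each of them, $y\cup S$ lies in at least $k^{-h-t}|G|\binom km/\binom nm$ members of $G$, because the corresponding flag is not of type 1 or 2. A member contains only $\binom km$ sets $y$. Therefore, $S$ lies in at least $k^{-h-t}|G|\,Y/\binom nm\ge k^{-O(t)}\xi^2R$ members. \qed

\medskip
\noindent
{\em Proof of Theorem~6.} Let $A$ be $(t-1)$-avoiding with $|A|\ge R$. No $t$-set lies in more than $R$ members, so Lemma~12 gives $|A|\le k^{O(t)}R$. Put $\beta=e^{-ck/20}$.

First, we show that $A$ can be made $t$-intersecting by deleting at most $2\beta R$ members. As long as at least $\beta R$ members remain, Lemma~12 gives a $t$-set $S_i$ contained in at least $k^{-O(t)}\beta^2R$ of them. Move all remaining members that contain $S_i$ into a class $A_i$. We obtain $s\le k^{O(t)}\beta^{-2}$ classes. Delete the fewer than $\beta R$ members that are left over.

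For $i\ne j$ and $0\le\sigma,\tau\le t$, consider the two families of $(k-t)$-sets
\begin{align*}
&\{a\setminus S_i\;:\;a\in A_i,\ |(a\setminus S_i)\cap S_j|=\sigma\},\\
&\{b\setminus S_j\;:\;b\in A_j,\ |(b\setminus S_j)\cap S_i|=\tau\}.
\end{align*}
For the members $a,b$ occurring here, we have
$$|a\cap b|=|S_i\cap S_j|+\sigma+\tau+|(a\setminus S_i)\cap(b\setminus S_j)|.$$
Let $\ell=t-1-|S_i\cap S_j|-\sigma-\tau$. If $\ell<0$, then always $|a\cap b|\ge t$. Otherwise, the two families form an $\ell$-avoiding pair. By Theorem~5, we can then achieve $|a\cap b|\ge t$ by deleting at most $2e^{-c(k-t)}\binom n{k-t}\le4\beta^{10}R$ members. Over all choices of $i,j,\sigma,\tau$, these deletions cost at most $4s^2(t+1)^2\beta^{10}R\le\beta R$ members, as required.

The remaining $t$-intersecting family has more than $R/2$ members. By the nontrivial-intersection theorem of Ahlswede and Khachatrian~\cite{AK96}, for $n>(t+1)(k-t+1)$ a $t$-intersecting family that is not contained in a star is no larger than the larger of $F(t+2,t+1)$ and
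$$\big\{x\;:\;[t]\subseteq x,\ x\cap([k+1]\setminus[t])\ne\emptyset\big\}\cup\big\{[k+1]\setminus\{i\}\;:\;i\in[t]\big\}.$$
Both have at most $2k\binom{n-t-1}{k-t-1}\le2kpR<R/2$ members. Hence, there is a $t$-set $S$ such that the family $E=\{a\in A:S\not\subseteq a\}$ has size $\xi R$ with $\xi\le2\beta$.

\smallskip

Suppose that $\xi>0$. Apply Lemma~12 to $E$, and then group the members by their trace on $S$. We find a $t$-set $S'$ and a proper subset $u$ of $S$ such that at least $k^{-O(t)}\xi^2R$ members $a\in E$ satisfy $S'\subseteq a$ and $a\cap S=u$. Their intersections with $W=[n]\setminus(S\cup S')$ form a family $X$ of $k_1$-sets, where $k-2t\le k_1\le k-t$. Since $\binom{|W|}{k_1}\le R$, the density of $X$ is at least $k^{-O(t)}\xi^2$.

Let $j=t-1-|u|$, so that $0\le j\le k_1/4$. By Lemma~11, at least $k^{-O(t)}\sqrt\xi\binom{|W|}j$ of the $j$-subsets $I$ of $W$ lie in a member of $X$. For each such $I$, fix $a\in E$ with $I\subseteq a$ and $a\cap S=u$. Extend $S\cup I$ to a $k$-set $b$ by adding elements outside $a\cup S$. This can be done in at least $\binom{n-2k}{k-t-j}$ ways. We have $a\cap b=u\cup I$, a set of size $t-1$, so $b\notin A$. Each $b$ arises from at most $k^t$ sets $I$, and
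$$\binom{|W|}j\binom{n-2k}{k-t-j}\ge\binom{n-2k}{k-t}\ge R/2.$$
Thus, at least $k^{-O(t)}\sqrt\xi\,R$ members of the star with center $S$ are missing from $A$. Since $\xi\le2e^{-ck/20}$, this number exceeds $\xi R=|E|$, contradicting $|A|\ge R$. Therefore, $E=\emptyset$, and $A$ is a star. \qed

\medskip

The main result is now immediate.

\medskip
\noindent
{\em Proof of Theorem~1.} Let $A$ be $(t-1)$-avoiding with $|A|\ge M$, and let $C$ be at least four times the constants in Theorems~2 and~6. If $n\ge k^5$, then $\min(k,n/k)=k$, and $A$ is a star by Theorem~6. Otherwise, $\log(n/k)\le4\log\min(k,n/k)$. Then Theorem~2 applies to the pair $(A,A)$ and shows that $A$ is $t$-intersecting. In both cases, the theorem of Ahlswede and Khachatrian~\cite{AK97} implies that $|A|=M$ and that $A$ is a Frankl family. \qed

\section{The remaining values of the parameters}\label{rest}

The logarithm in Theorem~2 is necessary. Let $n\ge6k$, split $[n]$ into two parts as equally as possible, and let $A$ and $B$ consist of all $k$-subsets of the first and of the second part, respectively. This pair is $(t-1)$-avoiding for every $t\ge2$, and both families have at least $3^{-k}N$ members. On the other hand, $M\le\binom kt\binom{n-t}{k-t}\le2^kp^tN$. So the conclusion of Theorem~2 fails whenever $k<t\log(n/k)/\log6$.

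For a single family, some condition of the form $k=\Omega(t)$ is needed. If $t\le k\le2t-2$ and $n$ is large, a greedy packing gives a family of order $n^{t-1}$ in which all intersections are smaller than $t-1$, whereas a star has order $n^{k-t}$. We expect that the logarithm in Theorem~1 can be removed, but we have not been able to prove this. It enters through the $k^{O(t)}$ choices for the kernel in Lemma~12.

Our proof also leaves open the range $2k<n<Ck$, which for fixed $t$ is largely covered by~\cite{EKL24}. The main obstacle is Lemma~10, as its loss $e^{-15k^2/n}$ has to be absorbed by the exponential gain in Lemma~9. It seems likely that the conclusion of Theorem~1 holds whenever $n\ge(2+\varepsilon)k$ and $k\ge C(\varepsilon)t$.

\smallskip

We close with a reformulation in terms of communication complexity. Suppose that two players each hold a $k$-set and wish to decide whether the sets share exactly $t-1$ elements. The all-$0$ submatrices of the communication matrix are precisely the $(t-1)$-avoiding pairs. In its range, Theorem~2 determines their largest area, and shows that every submatrix of that area certifies the stronger fact that the intersection has at least $t$ elements.

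\end{document}
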